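\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\eop}{\hfill$\Box$\bigskip}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\numberwithin{equation}{section}

\title{\bf Optimal expansions of Gaussian vectors, small balls and cotype}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every Gaussian random vector in a Banach space has a series expansion whose $n$-th remainder exceeds the radius of the centered ball of probability $e^{-n}$ by a factor of order at most $\sqrt{\log n}$. In spaces of finite cotype this factor can be replaced by a constant, and in every other space it is attained. Likewise, scalar product quantization of Gaussian vectors is optimal up to a constant exactly in the spaces of finite cotype. The proofs rest on an extension of the Maurey-Pisier theorem from independent to log-concave coefficients.
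\end{abstract}

\bigskip
\noindent {\em Key words: Gaussian measure, optimal expansion, small ball probability, cotype, log-concave distribution, functional quantization.}

\section{Introduction}

How fast a series expansion of a Gaussian vector can converge is a basic question about Gaussian measures (see \cite{KL02}, \cite{LL}, \cite{Pi89}). Luschgy and Pag\`es \cite{LP09} described all expansions and found rate optimal ones for several processes by explicit computation. Our aim is a sharp bound which applies to every Gaussian vector.

Throughout, $X \neq 0$ is a centered Gaussian random vector in a real separable Banach space $(E,\|\cdot\|)$, $H \subset E$ is its reproducing kernel Hilbert space, and $\xi_1,\xi_2,\ldots$ are independent standard normal variables. Following \cite{LP09}, we say that $(f_j)_{j\ge1}$ is {\em admissible} for $X$ when $\sum \xi_j f_j$ converges a.s.\ and has the distribution of $X$. Finite sequences are padded with zeros. By \cite{LP09}, Theorem 1, the admissible sequences are the Parseval frames of $H$. The least possible remainder is
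\begin{equation}
l_n(X) := \inf\Big\{ \E\Big\|\sum_{j\ge n}\xi_j f_j\Big\| : (f_j) \mbox{ admissible for } X\Big\},
\end{equation}
and an admissible sequence whose remainders are of this order is {\em rate optimal}. We compare $l_n(X)$ with the {\em small ball radius}
\begin{equation}
r_s(X) := \min\{\varepsilon > 0 : \P(\|X\|\le\varepsilon)\ge e^{-s}\},\quad s>0 .
\end{equation}
This radius is governed by the metric entropy of the unit ball of $H$ (see \cite{KuL}, \cite{LL}, and \cite{Mo} for a description without regularity assumptions). It also measures how well $X$ can be approximated by an arbitrary random vector with about $e^s$ values (see \cite{DFMS}).

Li and Linde \cite{LL} proved that a bound $O(n^{-\vartheta}(\log n)^\gamma)$, $\vartheta>0$, for $l_n(X)$ implies the same bound for $r_n(X)$. Using an estimate of Pisier (\cite{Pi89}, Chapter 9), they obtained the converse for $K$-convex spaces, and for general spaces with an additional factor $\log n$; see also \cite{KL17}. For Brownian motion in ${\cal C}([0,1])$ the ratio $l_n/r_n$ is of order $\sqrt{\log n}$. This leaves two questions: how large can the ratio be, and in which spaces is it always bounded? We answer both.

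For $q\in[2,\infty)$, let $C_q(E)\in[1,\infty]$ be the best constant in
\[
\Big(\sum_i\|x_i\|^q\Big)^{1/q}\le C_q(E)\Big(\E\Big\|\sum_i\epsilon_i x_i\Big\|^2\Big)^{1/2},
\]
where $(x_i)$ is a finite family in $E$ and the $\epsilon_i$ are independent symmetric signs. The space has {\em finite cotype} if $C_q(E)<\infty$ for some $q$. Set
\[
\Theta(E):=\inf_{q\ge2}\sqrt{q\log(eC_q(E))},\qquad
\Theta_s(E):=\min\big\{\Theta(E),\sqrt{\log(e+s)}\big\}.
\]
We write $a_n\approx b_n$ if $a_n=O(b_n)$ and $b_n=O(a_n)$, and we call a positive nonincreasing sequence {\em regular} if $a_{2n}\approx a_n$.

\begin{Thm}\label{main}
(a) There is a universal constant $c$ such that every $X$ has an admissible sequence $(f_j)$ with
\begin{equation}\label{eqmain}
\E\Big\|\sum_{j\ge n}\xi_j f_j\Big\|\le c\,\Theta_n(E)\,r_n(X)\quad\mbox{for every } n\ge1 .
\end{equation}
(b) If $E$ has finite cotype and one of the sequences $(l_n(X))$, $(r_n(X))$ is regular, then $l_n(X)\approx r_n(X)$ and the sequence in (a) is rate optimal.

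\smallskip\noindent
(c) If $E$ does not have finite cotype, then for every $\vartheta>0$ there is a centered Gaussian vector $X$ in $E$ with
\[
r_n(X)\approx n^{-\vartheta}\quad\mbox{and}\quad l_n(X)\approx n^{-\vartheta}\sqrt{\log n}.
\]
\end{Thm}

Thus the worst ratio $l_n/r_n$ in a Banach space is either bounded or of order $\sqrt{\log n}$, and the dividing property is finite cotype rather than $K$-convexity. Part (a) needs no regularity. The expansion comes from the principal axes of $X$ conditioned to lie in a small ball. The same construction shows that, in spaces of finite cotype, quantizing the coefficients of a suitable expansion one by one is optimal up to a constant among all quantizers of the same size (Theorem \ref{quant}).

A conditioned Gaussian vector is log-concave, but its coordinates are dependent. The main step is therefore a comparison of log-concave and Gaussian coefficients (Theorem \ref{comp}). For independent coefficients in spaces of finite cotype this is a theorem of Maurey and Pisier \cite{MP}. For log-concave vectors in $\R^d$ it is known up to a factor $\sqrt{\log d}$, by results of Eldan and Lehec \cite{EL} and of Bizeul and Klartag \cite{BK} combined with the third moment bound of Letwin \cite{Le}; see \cite{Bi}, Theorem 1.2. We use the same bound and, like \cite{EL} and \cite{BK}, Eldan's stochastic localization \cite{El}. The new point is the removal of the dimension. The covariance of a Gaussian measure restricted to a convex body was used by Bobkov \cite{Bo}, and Paouris and Pathak \cite{PP} derived sharp mean width estimates in Bobkov's position.

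Section 2 is devoted to the comparison theorem. Theorem \ref{main} is proved in Section 3, and Section 4 deals with quantization. The letter $c$ stands for positive universal constants which may change from line to line. Further dependence is shown by subscripts.

\section{The finite dimensional setting}

We write $|\cdot|$ for the Euclidean norm on $\R^d$ and $G$ for a standard normal vector in $\R^d$. For a $d\times d$ matrix $M$, $\|M\|$ is the operator norm and $\|M\|_p=(\tr (M^TM)^{p/2})^{1/p}$ the Schatten norm. For a linear map $S:\R^d\to E$ let
\[
\ell(S):=(\E\|SG\|^2)^{1/2}.
\]
We use Anderson's inequality in two forms: a Gaussian ball probability does not decrease if the ball is moved to the origin, and the probability of a centered ball does not decrease if the covariance is made smaller. One has
\begin{equation}\label{ideal}
\ell(SM)\le\ell(S)\|M\|,\qquad \E\|SG\|\le\ell(S)\le2\,\E\|SG\| .
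\end{equation}
The last estimate follows from $\operatorname{Var}\|SG\|\le\|S\|^2\le\frac\pi2(\E\|SG\|)^2$.

A random vector $Y$ in $\R^d$ is {\em log-concave} if it has a log-concave density $g$, and {\em isotropic} if it is centered with covariance $I$. If $Y$ has distribution $\mu$ and covariance $A$, then
\begin{equation}\label{Delta}
\Delta(Y)=\Delta(\mu):=\int g\log g\,dx+\frac12\log\det(2\pi eA)
\end{equation}
is the relative entropy of $\mu$ with respect to the Gaussian distribution with the same mean and covariance. It is nonnegative and invariant under invertible affine maps.

\begin{Thm}\label{comp}
Let $Y$ be isotropic and log-concave in $\R^d$ and let $S:\R^d\to E$ be linear.

\smallskip\noindent
(a) If $E$ has finite cotype, then
\[
\frac{\ell(S)}{c\,\Theta(E)}\le\E\|SY\|\le c\,\Theta(E)\,\ell(S).
\]
(b) If $E$ is arbitrary and $Y$ is bounded, then
\[
\ell(S)\le c\sqrt{\log(e+\Delta(Y))}\;\E\|SY\| .
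\]
\end{Thm}

We may assume $S\ne0$. Cotype enters only through the first lemma. It is an instance of Pisier's noncommutative factorization theorem \cite{Pi86}, and we reproduce his argument in the form needed here.

\begin{Lem}\label{state}
Assume $C_q=C_q(E)<\infty$. There is a positive definite matrix $\rho$ with $\tr\rho=1$ such that, for every matrix $M$,
\[
\ell(SM)\le2C_q\,\ell(S)\,\|M\|^{1-2/q}\,\|\rho^{1/2}M\|_2^{2/q}.
\]
\end{Lem}
{\bf Proof.} Let $\Lambda>0$ be the supremum of $\sum_i\ell(SM_i)^q$ over all finite families with $\sum_iM_iM_i^T\le I$. For such a family and independent copies $G_i$ of $G$, Jensen's inequality and the definition of $C_q$ give
\[
\Big(\sum_i\ell(SM_i)^q\Big)^{2/q}\le\E\Big(\sum_i\|SM_iG_i\|^q\Big)^{2/q}\le C_q^2\,\E\Big\|S\sum_iM_iG_i\Big\|^2\le C_q^2\,\ell(S)^2 .
\]
Hence $\Lambda\le C_q^q\ell(S)^q$.

For $n\ge1$ choose a family with $\sum_i\ell(SM_i)^q\ge(1-1/n)^q\Lambda$ and consider the seminorm
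\[
\nu_n(B):=\Big(\Lambda^{-1}\sum_i\ell(SBM_i)^q\Big)^{1/q}
\]
on symmetric matrices. Then $\nu_n(B)\le\|B\|$ and $\nu_n(I)\ge1-1/n$. If $\|M\|\le1$ and $B=I-MM^T$, then $MM^T+B^2\le I$. So the family consisting of $M$ and the $BM_i$ is allowed in the definition of $\Lambda$, and
\begin{equation}\label{extremal}
\Lambda^{-1}\ell(SM)^q+\nu_n(I-MM^T)^q\le1 .
\end{equation}
By the Hahn-Banach theorem there are linear forms $\phi_n$ with $|\phi_n|\le\nu_n$ and $\phi_n(I)=\nu_n(I)$. A limit point $\phi$ satisfies $|\phi(B)|\le\|B\|$ and $\phi(I)=1$. Therefore $\phi(B)=\tr(\rho_0B)$ with $\rho_0\ge0$ and $\tr\rho_0=1$. By (\ref{extremal}), for $\|M\|\le1$,
\[
\ell(SM)^q\le\Lambda\big(1-(1-\phi(MM^T))^q\big)\le q\Lambda\tr(\rho_0MM^T).
\]
Take $\rho=(\rho_0+I/d)/2$ and use homogeneity and $(2q)^{1/q}\le2$. \eop

In the situation of Lemma \ref{state}, let $p$ be the smallest even integer with $p\ge q(2+\log C_q)$ and let $D:=\rho^{1/p}$. Then
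\begin{equation}\label{pD}
4\le 2q\le p\le3q\log(eC_q),\qquad\|D\|_p=1 .
\end{equation}

\begin{Lem}\label{split}
Let $\lambda>0$. Every matrix $M$ has a decomposition $M=M'+M''$, Borel measurable in $M$, with
\[
\|M'\|\le12\lambda,\qquad\ell(SM'')\le12\lambda\,\ell(S)\,(\|DM\|_p/\lambda)^{p/q}.
\]
In particular,
\begin{equation}\label{factor}
\ell(SM)\le24\,\ell(S)\,\|DM\|_p .
\end{equation}
\end{Lem}
{\bf Proof.} By homogeneity let $\lambda=1$. For $j\in\Z$ let $P_j$ and $\Pi_j$ be the spectral projections of $D$ and of $(M^TD^2M)^{1/2}$, respectively, for the interval $[e^j,e^{j+1})$. Since $D$ is invertible, $M$ is the finite sum of the matrices
\[
M_k:=\sum_jP_{j-k}M\Pi_j,\quad k\in\Z .
\]
The block $P_{j-k}M\Pi_j=(P_{j-k}D^{-1})(DM\Pi_j)$ has norm at most $e^{k+1}$. For fixed $k$ these blocks act on orthogonal subspaces and have orthogonal ranges, so $\|M_k\|\le e^{k+1}$. Moreover $\rho\le e^{p(j-k+1)}I$ on the range of $P_{j-k}$, so that
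\[
\|\rho^{1/2}M_k\|_2^2\le e^{2(k+1)}\sum_je^{p(j-k+1)}\rank\Pi_j\le e^{2(k+1)}e^{-p(k-1)}\|DM\|_p^p .
\]
Lemma \ref{state} yields
\[
\ell(SM_k)\le2C_q\,e^{k+1}e^{-(k-1)p/q}\,\ell(S)\,\|DM\|_p^{p/q}.
\]
Put $M'=\sum_{k\le1}M_k$ and $M''=\sum_{k\ge2}M_k$. We have $\sum_{k\le1}e^{k+1}\le12$. Since $p/q\ge2+\log C_q$, we also have
\[
\sum_{k\ge2}2C_q\,e^{k+1}e^{-(k-1)p/q}\le\sum_{k\ge2}2e^{3-k}\le12 .
\]
This proves the first assertion. For (\ref{factor}) take $\lambda=\|DM\|_p$ and use (\ref{ideal}). \eop

We need two results on log-concave distributions. The first is due to Letwin (\cite{Le}, Theorem 1.2 and the proof of Theorem 1.1); see also Chen and Klartag \cite{CK} and \cite{Bi}, Appendix A. For every isotropic log-concave vector $Z$ in $\R^d$ and every unit vector $v$,
\begin{equation}\label{third}
\big\|\E\,\langle Z,v\rangle ZZ^T\big\|_2^2\le8 .
\end{equation}
By the symmetry of third moments, this is the same as $\sum_i(\E\,Z_iZZ^T)^2\le8I$. The second is Harg\'e's inequality \cite{Ha}. If a probability measure $\nu$ with mean $a$ has a log-concave density with respect to $N(0,Q^{-1})$, then
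\begin{equation}\label{harge}
\int F(x-a)\,d\nu(x)\le\E F(Q^{-1/2}G)\quad\mbox{for every convex } F:\R^d\to\R .
\end{equation}

Next we recall Eldan's process (see \cite{El}, Section 2, and \cite{EL}). Let $Y$ be bounded, isotropic and log-concave, with distribution $\mu$ and density $g$. Let $W$ be a Brownian motion in $\R^d$. Denote by $\mu_t$ the probability measure whose density $g_t(x)$ is proportional to $\exp(\langle\theta_t,x\rangle-\langle Q_tx,x\rangle/2)g(x)$, and by $a_t$ and $A_t$ its mean and covariance, where
\[
d\theta_t=A_t^{-1/2}dW_t+A_t^{-1}a_t\,dt,\qquad dQ_t=A_t^{-1}dt,\qquad\theta_0=0,\ Q_0=0 .
\]
This system has a unique solution for all $t\ge0$. The measures $\mu_t$ are log-concave, and
\begin{gather}
dg_t(x)=g_t(x)\,\langle A_t^{-1/2}(x-a_t),dW_t\rangle,\label{dens}\\
da_t=A_t^{1/2}dW_t,\qquad dA_t=\sum_iT^i_t\,dW^i_t-A_t\,dt,\label{aA}
\end{gather}
with $T^i_t=\int(x-a_t)(x-a_t)^T\,(A_t^{-1/2}(x-a_t))_i\,d\mu_t(x)$. By (\ref{dens}), $\int\|Sx\|\,d\mu_t(x)$ is a bounded martingale. So for every bounded stopping time $\tau$,
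\begin{equation}\label{jensen}
\E\|SY\|=\E\int\|Sx\|\,d\mu_\tau(x)\ge\E\|Sa_\tau\| .
\end{equation}

We replace $A_t^{1/2}$ by a nonsymmetric square root which obeys a simple equation.

\begin{Lem}\label{root}
In the filtration of $W$ there are a Brownian motion $B$, a matrix process $L$ with $L_0=I$ and adapted symmetric matrices $U^1_t,\ldots,U^d_t$ with the following properties. Setting $\Sigma_t:=\sum_i(U^i_t)^2$ and $K_t:=e^{-t/2}L_t$, we have
\begin{gather}
dL_t=L_t\Big(\sum_iU^i_t\,dW^i_t-\frac12\Sigma_t\,dt\Big),\qquad A_t=K_tK_t^T,\qquad a_t=\int_0^tK_s\,dB_s,\label{eqL}\\
\Sigma_t\le2I,\qquad\E\int_0^\infty\tr\Sigma_t\,dt\le\Delta(Y).\label{Sigma}
\end{gather}
\end{Lem}
{\bf Proof.} We omit the time index. Let $V_i:=\frac12T^iA^{-1}$ and let $L$ solve the linear equation
\[
dL=\sum_iV_iL\,dW^i-\frac12\sum_iV_i^2L\,dt,\qquad L_0=I .
\]
By It\^o's formula $Z=LL^T$ solves
\[
dZ=\sum_i(V_iZ+ZV_i^T)\,dW^i+\sum_i\Big(V_iZV_i^T-\frac12V_i^2Z-\frac12Z(V_i^T)^2\Big)dt,\qquad Z_0=I .
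\]
By (\ref{aA}) so does $Z=e^tA$. Indeed, in this case $V_iZ+ZV_i^T=e^tT^i$, and the three products in the drift all equal $\frac14e^tT^iA^{-1}T^i$. Uniqueness gives $LL^T=e^tA$.

Hence $O:=K^{-1}A^{1/2}$ is orthogonal, $B:=\int O\,dW$ is a Brownian motion and $da=K\,dB$. The matrices
\[
U^i:=L^{-1}V_iL=\frac12\,O\,(A^{-1/2}T^iA^{-1/2})\,O^T
\]
are symmetric and satisfy (\ref{eqL}). Applying (\ref{third}) to the image of $\mu_t$ under $x\mapsto A^{-1/2}(x-a)$ gives $\Sigma\le2I$.

By (\ref{dens}), the drift of $g_t(x)\log g_t(x)$ is $\frac12|A^{-1/2}(x-a)|^2g_t(x)$. After stopping we may integrate in $x$, since $\mu$ has compact support and $\log g\in L^1(\mu)$. Thus $\int g_t\log g_t$ has the constant drift $d/2$. By (\ref{eqL}), $\log\det L$ has drift $-\tr\Sigma$, and $\frac12\log\det A=\log\det L-td/2$. It follows that
\[
\Delta(\mu_t)+\int_0^t\tr\Sigma_s\,ds
\]
is a local martingale. Being nonnegative it is a supermartingale, and the last assertion follows. \eop

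\begin{Lem}\label{moments}
Let $p\ge4$ be an even integer.

\smallskip\noindent
(a) If $\|D\|_p=1$ and $0\le s\le t\le1/p$, then
\[
(\E\|DK_t\|_p^p)^{1/p}\le e,\qquad(\E\|D(K_t-K_s)\|_p^p)^{1/p}\le6\sqrt{p(t-s)} .
\]
(b) Let $\tau:=\inf\{t:\|L_t-I\|_p\ge1/4\}$. If $p\ge4\log(e+\Delta(Y))$ and $0<\delta\le1$, then
\[
\P(\tau\le\delta/p)\le300\sqrt\delta .
\]
\end{Lem}
{\bf Proof.} We start with the computation behind the noncommutative Khintchine inequality. For a matrix process with $dN=\sum_iJ_i\,dW^i+R\,dt$, the drift of $\|N\|_p^p$ is at most
\begin{equation}\label{drift}
p\|N\|_p^{p-1}\|R\|_p+\frac{p(p-1)}2\|N\|_p^{p-2}\,v,
\end{equation}
where $v:=\max\{\|\sum_iJ_iJ_i^T\|_{p/2},\|\sum_iJ_i^TJ_i\|_{p/2}\}$. To see this, write $\tilde N=\left(\begin{smallmatrix}0&N\\N^T&0\end{smallmatrix}\right)$, so that $\|N\|_p^p=\frac12\tr\tilde N^p$. The second derivative in the direction $J$ is
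\[
\frac p2\sum_{k=0}^{p-2}\tr(\tilde N^k\tilde J\tilde N^{p-2-k}\tilde J)\le\frac{p(p-1)}2\tr(\tilde N^{p-2}\tilde J^2).
\]
Here we diagonalized $\tilde N$ and used $x^ky^{p-2-k}+x^{p-2-k}y^k\le x^{p-2}+y^{p-2}$. H\"older's inequality for the two diagonal blocks gives $\sum_i\tr(\tilde N^{p-2}\tilde J_i^2)\le2\|N\|_p^{p-2}v$, and (\ref{drift}) follows from It\^o's formula.

(a) The equation for $L$ in (\ref{eqL}) has bounded coefficients, so $L$ has moments of all orders. For $F\ge0$ and $r\ge1$ we have
\begin{equation}\label{cp}
\Big\|\sum_iU^iFU^i\Big\|_r\le2\|F\|_r .
\end{equation}
Indeed, let $(x_k)$ and $(y_j)$ be orthonormal eigenbases of $F$ and of $\sum_iU^iFU^i$. The eigenvalues of the second matrix arise from those of the first by applying the matrix with entries $\sum_i\langle U^ix_k,y_j\rangle^2$. Its row and column sums are at most $\|\Sigma\|\le2$, so its norm on $\ell_r$ is at most $2$.

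Both $DL_t$ and $D(L_t-L_s)$ have the coefficients $J_i=DL_tU^i_t$ and $R=-\frac12DL_t\Sigma_t$. By (\ref{Sigma}) and (\ref{cp}),
\[
\|R\|_p\le\|DL_t\|_p,\qquad v\le2\|DL_t\|_p^2 .
\]
So the drift of $\|DL_t\|_p^p$ is at most $p^2\|DL_t\|_p^p$, and $\E\|DL_t\|_p^p\le e^{p^2t}\le e^p$. Now let $y(t):=\E\|D(L_t-L_s)\|_p^p$. Then $y(s)=0$ and $y^{1/p}\le2e$. By (\ref{drift}) and H\"older's inequality,
\[
y'\le pe\,y^{1-1/p}+p(p-1)e^2y^{1-2/p}\le p(p+1)e^2y^{1-2/p}.
\]
Hence $y(t)^{2/p}\le2(p+1)e^2(t-s)\le25p(t-s)$. Passing from $L$ to $K$ increases the norm of the increment by at most $e(t-s)/2\le\sqrt{p(t-s)}$.

(b) Take $N=L-I$ and put $\beta_t=\tr\Sigma_t$. Then $\|\Sigma\|_r\le2\beta^{1/r}$ for $r\ge1$. Up to time $\tau$ we have $\|L\|\le5/4$, and therefore $\|R\|_p\le2\beta^{1/p}$ and $v\le4\beta^{2/p}$. Let $\eta>0$. By (\ref{drift}) and concavity, the drift of $(\|N\|_p^p+\eta)^{2/p}$ up to time $\tau$ is at most
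\[
2\|N\|_p\|R\|_p+(p-1)v\le\beta^{1/p}+4p\beta^{2/p}.
\]
Let $t=\delta/p$ and $b:=(\Delta(Y)/t)^{1/p}$. Letting $\eta\to0$, we get from Jensen's inequality and (\ref{Sigma})
\[
\frac1{16}\P(\tau\le t)\le\E\|N_{t\wedge\tau}\|_p^2\le t\,(b+4pb^2).
\]
It remains to note that $b\le e^{1/4}p^{1/p}\delta^{-1/p}\le2\delta^{-1/4}$. \eop

The last lemma is an observation of Maurey which is also used in \cite{EL}.

\begin{Lem}\label{maurey}
If $\Gamma$ is a progressively measurable matrix process with $\|\Gamma_s\|\le\lambda$, then
\[
\E\Big\|S\int_0^t\Gamma_s\,dB_s\Big\|\le\lambda\sqrt t\;\E\|SG\| .
\]
\end{Lem}
{\bf Proof.} Let $B'$ be a Brownian motion independent of $W$. By L\'evy's theorem, $\int_0^t\Gamma\,dB+\int_0^t(\lambda^2I-\Gamma\Gamma^T)^{1/2}dB'$ is distributed as $\lambda\sqrt t\,G$. Its conditional expectation given $W$ is the first integral. Apply Jensen's inequality. \eop

\noindent{\bf Proof of Theorem \ref{comp}.} (a) By conditioning $Y$ on a large ball, renormalizing and passing to the limit, we may assume that $Y$ is bounded. Fix $q$ with $C_q(E)<\infty$ and take $p$ and $D$ as in (\ref{pD}). It suffices to prove both inequalities with $\sqrt p$ in place of $\Theta(E)$. We claim that
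\begin{equation}\label{chain}
\E\|S(a_t-B_t)\|\le800\sqrt{pt}\,\sqrt t\;\ell(S),\qquad0<t\le1/p .
\end{equation}

For $0\le s<t$ let $\pi_m(s):=t2^{-m}\lfloor2^ms/t\rfloor$ and
\[
\Gamma^m_s:=K_{\pi_m(s)}-K_{\pi_{m-1}(s)},\quad m\ge1 .
\]
The process $\Gamma^m$ is constant on each of the $2^m$ dyadic subintervals of $[0,t)$, and its value there is known at the left endpoint. Since $K_0=I$ and $K$ is continuous in $L^2$,
\[
a_t-B_t=\sum_{m\ge1}\int_0^t\Gamma^m_s\,dB_s\quad\mbox{in } L^2 .
\]
Let $\lambda_m:=6\sqrt{pt}\,2^{-m/4}$. By Lemma \ref{moments}(a), $\E(\|D\Gamma^m_s\|_p/\lambda_m)^p\le2^{-mp/4}$. As $p\ge2q$, this gives
\begin{equation}\label{rare}
\E(\|D\Gamma^m_s\|_p/\lambda_m)^{p/q}\le2^{-m/2}.
\end{equation}
Split $\Gamma^m_s=\Gamma'_s+\Gamma''_s$ by Lemma \ref{split} with $\lambda=\lambda_m$. Both parts are adapted step processes on the same intervals. By Lemma \ref{maurey},
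\[
\E\Big\|S\int_0^t\Gamma'_s\,dB_s\Big\|\le12\lambda_m\sqrt t\;\ell(S).
\]
For $\Gamma''$ we use the triangle inequality over the $2^m$ intervals and condition on the past at each left endpoint. By Lemma \ref{split} and (\ref{rare}),
\[
\E\Big\|S\int_0^t\Gamma''_s\,dB_s\Big\|\le2^m\sqrt{t2^{-m}}\,\max_s\E\,\ell(S\Gamma''_s)\le12\lambda_m\sqrt t\;\ell(S).
\]
Since $24\sum_m\lambda_m\le800\sqrt{pt}$, the claim (\ref{chain}) follows.

By (\ref{jensen}), (\ref{ideal}) and (\ref{chain}),
\[
\E\|SY\|\ge\sqrt t\;\ell(S)\Big(\frac12-800\sqrt{pt}\Big).
\]
The choice $\sqrt{pt}=1/3200$ gives the lower bound.

For the upper bound take $t=1/p$. Then $\E\|Sa_t\|\le801\,\ell(S)$ by (\ref{chain}). The measure $\mu_t$ has a log-concave density with respect to $N(0,Q_t^{-1})$. So (\ref{jensen}), (\ref{harge}) and (\ref{factor}) yield
\[
\E\|SY\|\le\E\|Sa_t\|+\E\,\ell(SQ_t^{-1/2})\le\ell(S)\Big(801+24\,\E\|DQ_t^{-1}D\|_{p/2}^{1/2}\Big).
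\]
Matrix inversion is convex on positive definite matrices, hence $Q_t^{-1}\le t^{-2}\int_0^tA_s\,ds$. By Lemma \ref{moments}(a),
\[
\E\|DQ_t^{-1}D\|_{p/2}\le t^{-2}\int_0^t\E\|DK_s\|_p^2\,ds\le e^2p,
\]
which completes the proof of (a).

(b) Let $p$ be the smallest even integer with $p\ge4\log(e+\Delta(Y))$. Define $\delta$ by $300\sqrt\delta=1/64$, let $t=\delta/p$ and take $\tau$ from Lemma \ref{moments}(b). For $s\le t\wedge\tau$ we have $\|K_s-I\|\le1/4+s/2\le1/2$. Thus, by Lemma \ref{maurey},
\[
\E\|S(a_{t\wedge\tau}-B_{t\wedge\tau})\|\le\frac12\sqrt t\;\E\|SG\| .
\]
On the other hand, by the Cauchy-Schwarz inequality and (\ref{ideal}),
\[
\E\|SB_{t\wedge\tau}\|\ge\E\|SB_t\|-\sqrt t\;\ell(S)\,\P(\tau\le t)^{1/2}\ge\frac34\sqrt t\;\E\|SG\| .
\]
Now (\ref{jensen}) gives $\E\|SY\|\ge\sqrt t\,\ell(S)/8$. \eop

Since $C_2(S(\R^d))\le\sqrt d$, part (a) contains the comparison with the factor $\sqrt{\log d}$ quoted in the introduction. It also has the following consequence for infinite series.

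\begin{Cor}
Let $E$ have finite cotype and assume that $(\eta_1,\ldots,\eta_d)$ is isotropic and log-concave for every $d$. Then $\sum\eta_jf_j$ converges in $L^1_E$ if and only if $\sum\xi_jf_j$ converges a.s. In this case the $L^1_E$-norms of the remainders of the two series agree up to the factor $c\,\Theta(E)$.
\end{Cor}
{\bf Proof.} Each $(\eta_n,\ldots,\eta_m)$ is isotropic and log-concave, and a Gaussian series converges a.s.\ if and only if it converges in $L^1_E$. Apply Theorem \ref{comp}(a) and the Cauchy criterion. \eop

\section{The Banach space setting}

We return to the Gaussian vector $X$ and write $r_s=r_s(X)$ and $l_n=l_n(X)$. The next result says that the cost of confining $X$ to a small ball can be spent on shrinking the coefficients of one orthonormal expansion.

\begin{Thm}\label{cond}
For every $s>0$ there are an orthonormal basis $(f_j)$ of $H$ and numbers $\sigma_j\in(0,1]$, all but finitely many equal to $1$, such that
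\[
\prod_j\sigma_j\ge e^{-s}\quad\mbox{and}\quad\Big(\E\Big\|\sum_j\sigma_j\xi_jf_j\Big\|^2\Big)^{1/2}\le c\,\Theta_s(E)\,r_s .
\]
\end{Thm}
{\bf Proof.} Let $(h_j)$ be an orthonormal basis of $H$. Choose a finite $d$ with $1\le d\le\dim H$ and $\E\|\sum_{j>d}\xi_jh_j\|^2\le r_s^2$. Put $Sx=\sum_{j\le d}x_jh_j$. As $S$ is injective, $C:=\{x\in\R^d:\|Sx\|\le r_s\}$ is a symmetric convex body. By Anderson's inequality, $\P(G\in C)\ge e^{-s}$.

Let $Z$ have the distribution of $G$ conditioned on $G\in C$. It is bounded, centered and log-concave. Let $A$ be its covariance, with eigenvalues $\lambda_j>0$ and orthonormal eigenvectors $v_j$. Inserting the density of $Z$ in (\ref{Delta}) gives
\begin{equation}\label{budget}
\Delta(Z)+\frac12\sum_{j\le d}(\lambda_j-1-\log\lambda_j)=-\log\P(G\in C)\le s .
\end{equation}
All terms on the left are nonnegative, so $\Delta(Z)\le s$. Theorem \ref{comp}, applied to $A^{-1/2}Z$ and $SA^{1/2}$, shows that
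\[
\ell(SA^{1/2})\le c\,\Theta_s(E)\,\E\|SZ\|\le c\,\Theta_s(E)\,r_s .
\]
For $j\le d$ set $f_j=Sv_j$ and $\sigma_j^2=\min\{1,e\lambda_j\}$. For $j>d$ set $f_j=h_j$ and $\sigma_j=1$. Since $-\log\sigma_j^2\le\lambda_j-1-\log\lambda_j$ for $j\le d$, (\ref{budget}) gives $\prod\sigma_j\ge e^{-s}$. Finally, the $L^2_E$-norm of $\sum\sigma_j\xi_jf_j$ is at most $\sqrt e\,\ell(SA^{1/2})+r_s$, and $\Theta_s(E)\ge1$. \eop

There is an elementary converse. For $\sigma\le1$ the density of $N(0,\sigma^2)$ with respect to $N(0,1)$ is at most $1/\sigma$. By Markov's inequality, every admissible $(f_j)$ and all $\sigma_j\in(0,1]$ with $\prod\sigma_j\ge e^{-s}$ therefore satisfy
\[
r_{s+\log2}\le2\,\E\Big\|\sum_j\sigma_j\xi_jf_j\Big\| .
\]
So in a space of finite cotype, this way of bounding small ball probabilities from below is always sharp up to a constant factor in the radius and a factor $2$ in the probability.

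For lower bounds on $l_n$ we use a standard volume argument (compare \cite{LL}).

\begin{Lem}\label{lower}
If $(r_n)$ or $(l_n)$ is regular, then $r_n=O(l_n)$.
\end{Lem}
{\bf Proof.} Let $(f_j)$ be admissible, $X'=\sum_{j<n}\xi_jf_j$ and $X''=\sum_{j\ge n}\xi_jf_j$. For $0<\eta\le1$, a change of scale in $\R^{n-1}$ and Anderson's inequality give
\[
\P(\|X'\|\le\eta r_n)\ge\eta^n\,\P(\|X'\|\le r_n)\ge\eta^ne^{-n}.
\]
Also $\P(\|X''\|\le2\E\|X''\|)\ge1/2$. Taking $\eta=e^{2-k}$ and using independence, we obtain
\begin{equation}\label{rec}
r_{kn}\le2l_n+e^{2-k}r_n,\qquad k\ge2,\ n\ge1 .
\end{equation}
A regular sequence satisfies $a_n\le k^\alpha a_{kn}$ for some $\alpha>0$ and all integers $k\ge2$, $n\ge1$. Fix $k$ with $e^{2-k}k^\alpha\le1/2$.

If $(r_n)$ is regular, then (\ref{rec}) gives $r_{kn}\le4l_n$, hence $r_n\le4k^\alpha l_n$. If $(l_n)$ is regular, then $z_i:=r_{k^i}/l_{k^i}$ satisfies $z_{i+1}\le2k^\alpha+z_i/2$ and is thus bounded. For $k^i\le n<k^{i+1}$ we get $r_n\le z_il_{k^i}\le z_ik^\alpha l_n$. \eop

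\noindent{\bf Proof of Theorem \ref{main}.} (a) For a closed subspace $F\subset H$ let $X_F$ denote the Gaussian series over an orthonormal basis of $F$. By Anderson's inequality $\E\|X_F\|$ increases with $F$. For $k\ge0$ apply Theorem \ref{cond} with $s=2^k$, and let $F_k$ be spanned by the basis vectors for which $\sigma_j<e^{-8}$. Then
\[
\dim F_k\le2^{k-3},\qquad\E\|X_{F_k^\perp}\|\le c\,e^8\,\Theta_{2^k}(E)\,r_{2^k}.
\]
Fix an orthonormal basis $(h_j)$ of $H$. The spaces
\[
H_k:=F_0+\cdots+F_k+\operatorname{span}\{h_j:j\le2^{k-2}\}
\]
increase, their union is dense in $H$, and $\dim H_k\le2^{k-1}$. Choose an orthonormal basis $(f_j)$ of $H$ such that every $H_k$ is spanned by an initial segment. It is admissible. If $2^{k-1}<n\le2^k$, then $f_j\perp F_k$ for all $j\ge n$. Since $r_{2^k}\le r_n$ and $\Theta_{2^k}(E)\le\sqrt2\,\Theta_n(E)$, we obtain (\ref{eqmain}).

(b) Combine (a) with Lemma \ref{lower}.

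(c) By the theorem of Maurey and Pisier \cite{MP}, a space without finite cotype admits linear maps $J_k:\R^{2^k}\to E$ with $\|x\|_\infty\le\|J_kx\|\le2\|x\|_\infty$. Let $G_k$ be independent standard normal vectors in $\R^{2^k}$ and define
\begin{equation}\label{example}
X:=\sum_{k\ge1}2^{-\vartheta k}J_kG_k .
\end{equation}
The series converges absolutely in $L^1_E$. For $i\in\Z$ let $\delta_i:=2^{\vartheta(i-|i|/2)}$. For every $m\ge1$,
\begin{equation}\label{deltas}
2\sum_{k\ge1}2^{-\vartheta k}\delta_{k-m}\le c_\vartheta2^{-\vartheta m}.
\end{equation}
The event that $\|G_k\|_\infty\le\delta_{k-m}$ for all $k$ has probability at least $\exp(-\kappa2^m)$, where
\[
\kappa:=-\sum_{i\in\Z}2^i\log\P(|\xi_1|\le\delta_i)<\infty .
\]
On this event $\|X\|\le c_\vartheta2^{-\vartheta m}$. Hence $r_n=O(n^{-\vartheta})$. In view of (a), it remains to show that $l_n\ge c_\vartheta n^{-\vartheta}\sqrt{\log n}$ for large $n$.

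Let ${\cal K}$ be the Hilbertian sum of the spaces $\R^{2^k}$ and define $S:{\cal K}\to E$ by $S((x_k))=\sum2^{-\vartheta k}J_kx_k$. Then $X$ has covariance $SS^*$. Let $(f_j)$ be admissible. By \cite{LP09}, Proposition 1, $f_j=Sy_j$ for a Parseval frame $(y_j)$ of $(\ker S)^\perp$. So $\sum_{j\ge n}\xi_jf_j$ has covariance $S(I-F)S^*$, where $F=\sum_{j<n}y_j\otimes y_j$ satisfies $0\le F\le I$ and $\rank F<n$.

Choose $d=2^k$ with $2n\le d<4n$. Let $P$ be the orthogonal projection onto the intersection of $\ker F$ with the $k$-th summand $\R^d$ of ${\cal K}$. Then $P\le I-F$ and $\rank P\ge d/2$. By Anderson's inequality,
\[
\E\Big\|\sum_{j\ge n}\xi_jf_j\Big\|\ge2^{-\vartheta k}\,\E\max_{i\le d}|\langle Pb_i,G_k\rangle|,
\]
where $(b_i)$ is the standard basis of $\R^d$. For a subspace $V$ of the range of $P$ with $\dim V\le d/4$ we have
\[
\sum_{i\le d}\operatorname{dist}(Pb_i,V)^2=\rank P-\dim V\ge d/4,
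\]
so some $Pb_i$ has distance at least $1/2$ from $V$. Inductively we find at least $d/4$ vectors $Pb_i$ with mutual distances at least $1/2$. By Sudakov's minoration (\cite{LT}, Theorem 3.18), the expected maximum is at least $c\sqrt{\log(d/4)}$. \eop

\noindent{\sc Examples} $\bullet$ Let $E$ be a Hilbert space and start the proof of Theorem \ref{cond} with the Karhunen-Lo\`eve basis. Then $C$ is invariant under sign changes of the coordinates, $A$ is diagonal, and one may keep this basis. The construction thus extends the Karhunen-Lo\`eve expansion to general norms.

\smallskip\noindent
$\bullet$ The spaces $L^1([0,1])$ and $\ell_1$ and the space of trace class operators on $\ell_2$ have cotype $2$ but are not $K$-convex. Theorem \ref{main}(b) applies to them.

\smallskip\noindent
$\bullet$ Let $E={\cal C}([0,T]^d)$, $\vartheta>0$ and $\gamma\ge0$. Assume that the $j$-th eigenvalue of the covariance of $X$ in $L^2(dt)$ is at least a constant multiple of $j^{-2\vartheta-1}\log(1+j)^{2\gamma}$. Then $l_n$ is at least of order $n^{-\vartheta}(\log n)^{\gamma+1/2}$ by \cite{KL02}, Proposition 4.1. If moreover $r_n=O(n^{-\vartheta}(\log n)^\gamma)$, then this order is exact and the sequence of Theorem \ref{main}(a) is rate optimal. Hence a small ball estimate can replace the assumption in \cite{LP09}, Proposition 4, that a H\"older continuous expansion with the right decay is already known.

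\section{Optimal product quantization}

The $N$-th quantization error of $X$ is
\[
e_N(X):=\inf\Big\{\E\min_{a\in\alpha}\|X-a\|:\alpha\subset E,\ 1\le\operatorname{card}\alpha\le N\Big\}.
\]
If a set $\alpha$ has mean error $\varepsilon$, the balls of radius $2\varepsilon$ around its points carry at least half of the mass. Anderson's inequality then gives the known bound (see \cite{DFMS})
\begin{equation}\label{anderson}
r_{\log2N}(X)\le2e_N(X).
\end{equation}

A {\em product quantizer} of size $N$ replaces an expansion $\sum\xi_jf_j$ of $X$ by $\sum\psi_j(\xi_j)f_j$. Here $\psi_j:\R\to\R$ is a Borel map with at most $N_j$ values, $\prod N_j\le N$, and $\psi_j=0$ when $N_j=1$. Let $e_N^{\rm prod}(X)\ge e_N(X)$ be the infimum of
\[
\E\Big\|\sum_j(\xi_j-\psi_j(\xi_j))f_j\Big\|
\]
over all admissible sequences and all such maps. Luschgy and Pag\`es \cite{LP07} estimated this error in the sup-norm for processes with H\"older continuous expansions. For fractional Brownian motion their rate exceeds the optimal one by a factor $\sqrt{\log\log N}$. This turns out to be the worst case.

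\begin{Thm}\label{quant}
(a) If $C_q=C_q(E)<\infty$, then for every $X$ and every $N\ge1$,
\[
e_N^{\rm prod}(X)\le c_{q,C_q}\,r_{\log2N}(X)\le2c_{q,C_q}\,e_N(X).
\]
(b) For every $E$, every $X$ and every $N\ge1$,
\[
e_{N^2}^{\rm prod}(X)\le c\sqrt{\log\log3N}\;e_N(X).
\]
(c) If $E$ does not have finite cotype, then the vector (\ref{example}) satisfies
\[
e_N(X)\approx(\log N)^{-\vartheta},\qquad e_N^{\rm prod}(X)\approx(\log N)^{-\vartheta}\sqrt{\log\log N}.
\]
\end{Thm}
{\bf Proof.} Take $(f_j)$ and $(\sigma_j)$ from Theorem \ref{cond} with $s=\log2N$. Let $k_j$ be the smallest integer $k\ge0$ with $2^{-k}\le4\sigma_j$. Only finitely many $k_j$ are positive, and for these $2^{k_j}<1/(2\sigma_j)$. Hence
\begin{equation}\label{alloc}
\prod_j2^{k_j}\le N,\qquad\Lambda:=\Big(\E\Big\|\sum_j2^{-k_j}\xi_jf_j\Big\|^2\Big)^{1/2}\le c\,\Theta_s(E)\,r_s .
\end{equation}
Every subseries has $L^2_E$-norm at most $\Lambda$.

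For $p\ge1$, the $L^p$-quantization error of $N(0,1)$ with $m$ points is at most $c_p/m$ (\cite{GL}, Theorem 6.2). For even $m$, symmetrize a codebook of size $m/2$ and let $\psi^{(m)}$ be the nearest neighbour map. Let $\psi^{(1)}=0$. Then $\psi^{(m)}$ has at most $m$ values, and $\xi_1-\psi^{(m)}(\xi_1)$ is symmetric with $L^p$-norm at most $c_p/m$.

(a) Let $k_j=0$ for $j>d$ and define $Sx=\sum_{j\le d}2^{-k_j}x_jf_j$, so that $\ell(S)\le\Lambda$. Take $p$, $\rho$ and $D$ as in (\ref{pD}), and quantize $\xi_j$ by $\psi_j=\psi^{(2^{k_j})}$. The variables $\eta_j:=2^{k_j}(\xi_j-\psi_j(\xi_j))$, $j\le d$, are independent and symmetric with $L^p$-norm at most $c_p$. The error of this product quantizer is at most $\E\|S\eta\|+\Lambda$.

Let $M$ be the diagonal matrix with entries $|\eta_j|$. Comparing signs with Gaussian variables and using (\ref{factor}), we get
\[
\E\|S\eta\|\le\sqrt{\pi/2}\;\E\,\ell(SM)\le c\Lambda\,\E\|DM\|_p .
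\]
The Lieb-Thirring inequality (see \cite{Bh}, Section IX.2) gives
\[
\|DM\|_p^p=\tr(DM^2D)^{p/2}\le\tr(D^pM^p)=\sum_j\rho_{jj}|\eta_j|^p .
\]
So $\E\|DM\|_p\le c_p$, and the assertion follows from (\ref{alloc}) and (\ref{anderson}).

(b) Take $p=2$ and $\psi_j=\psi^{(4^{k_j})}$. The size is at most $N^2$. For $k\ge1$ consider the finite block $I_k=\{j:k_j=k\}$, if it is nonempty, and let $d_k$ be its cardinality. Define $S_kx=\sum_{j\in I_k}x_jf_j$ on $\R^{I_k}$, so that $\ell(S_k)\le2^k\Lambda$. The vector $\zeta_k=(\xi_j-\psi_j(\xi_j))_{j\in I_k}$ satisfies $\E|\zeta_k|\le c4^{-k}\sqrt{d_k}$. If $O$ is an independent, uniformly distributed orthogonal matrix and $G$ is standard normal in $\R^{I_k}$, then
\[
\E\|S_kO\zeta_k\|=\frac{\E|\zeta_k|}{\E|G|}\,\E\|S_kG\|\le c\,2^{-k}\Lambda .
\]
Fix an orthogonal matrix $O_k$ for which the same bound holds. Replace the vectors $f_j$, $j\in I_k$, by the images of the standard basis under $S_kO_k$. The new sequence is again an orthonormal basis of $H$, and the resulting product quantizer has error at most $\Lambda+c\Lambda\sum_{k\ge1}2^{-k}$. Now use (\ref{alloc}) and (\ref{anderson}).

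(c) The lower bound for $e_N(X)$ follows from (\ref{anderson}) and Theorem \ref{main}(c). For the upper bound fix $m\ge1$. Round each coordinate of $G_k/\delta_{k-m}$ towards zero to obtain an integer vector $Z_k$. Almost surely only finitely many $Z_k$ are nonzero, so $Z=(Z_k)$ is a discrete random variable. By (\ref{deltas}),
\[
\hat X:=\sum_k2^{-\vartheta k}\delta_{k-m}J_kZ_k\quad\mbox{satisfies}\quad\|X-\hat X\|\le c_\vartheta2^{-\vartheta m}.
\]
A coordinate of $Z_k$ takes the value $j$ with probability at most $\exp(-j^2\delta_{k-m}^2/2)$. Therefore
\[
\sum_z\P(Z=z)^{1/2}\le\exp(\kappa'2^m),\qquad\kappa':=\sum_{i\in\Z}2^i\log\sum_{j\in\Z}e^{-j^2\delta_i^2/4}<\infty .
\]
For large $N$, choose $m$ maximal with $\kappa'2^m\le\frac14\log N$. Let $\alpha$ consist of $0$ and the values of $\hat X$ at those $z$ with $\P(Z=z)>1/N$. Then $\operatorname{card}\alpha\le N$, and the remaining $z$ have total probability at most $N^{-1/2}\exp(\kappa'2^m)\le N^{-1/4}$. Hence
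\[
e_N(X)\le c_\vartheta2^{-\vartheta m}+(\E\|X\|^2)^{1/2}N^{-1/8}=O((\log N)^{-\vartheta}).
\]

The upper bound for $e_N^{\rm prod}(X)$ now follows from (b). Finally, a product quantizer of size $N$ has at most $\log_2N$ indices with $N_j\ge2$. The sum over the other indices is symmetric and independent of these, and admissibility is invariant under permutations. So $e_N^{\rm prod}(X)\ge l_{\lfloor\log_2N\rfloor+1}(X)$, and Theorem \ref{main}(c) applies. \eop

Theorems \ref{main}, \ref{comp} and \ref{quant} combine to a characterization of finite cotype.

\begin{Cor}
For a separable Banach space $E$, each of the following properties implies the others.
\begin{itemize}
\item[(i)] $E$ has finite cotype.
\item[(ii)] $l_n(X)=O(r_n(X))$ for every centered Gaussian vector $X\neq0$ in $E$.
\item[(iii)] $e_N^{\rm prod}(X)\approx e_N(X)$ for every centered Gaussian vector $X\neq0$ in $E$.
\item[(iv)] There is a constant $c_E$ such that $\E\|SG\|\le c_E\,\E\|SY\|$ for every $d$, every linear $S:\R^d\to E$ and every isotropic log-concave $Y$ in $\R^d$.
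\end{itemize}
\end{Cor}
{\bf Proof.} Only (iv) $\Rightarrow$ (i) remains. If (i) fails, take $S=J_k$ as in (\ref{example}) and let $Y$ be uniform on $[-\sqrt3,\sqrt3]^{2^k}$. Then $\E\|SY\|\le2\sqrt3$, whereas $\E\|SG\|\to\infty$ as $k\to\infty$. \eop

\end{document}
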